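# A five element basis for the uncountable linear orders without large cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if ZFC is consistent, then so is the statement that the uncountable linear orders have a five element basis. In particular, Shelah's conjecture that every Aronszajn line contains a Countryman line has no large cardinal strength. The best previous upper bound, due to Krueger and Moore, was an inaccessible cardinal. Our model is a cardinal-preserving extension of an arbitrary model of GCH. It also contains a universal Aronszajn line, and its Aronszajn lines are better-quasi-ordered.

## 1. Introduction

For linear orders, $A\preceq B$ means that $A$ embeds into $B$, $A\equiv B$ means that each embeds into the other, and $A^*$ is the reverse of $A$. Two orders are *near* if some uncountable order embeds into both. An *interval* is a set $(u,v)$ with $u<v$. A nonempty order is *$\aleph_1$-dense* if it has no endpoints and all its intervals have size $\aleph_1$.

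An *Aronszajn line* is a linear order of size $\aleph_1$ containing no copy of $\omega_1$, $\omega_1^*$, or an uncountable set of reals. A *Countryman line* is an uncountable linear order whose square is a countable union of chains. Shelah [16] constructed one in ZFC. A Countryman line $C$ is Aronszajn and is not near $C^*$ (see [8, §1]).

### Previous results

Under $\diamondsuit$, Cummings, Eisworth and Moore [4] constructed a Countryman line that embeds into all its uncountable suborders. Shalev [15] constructed $2^{\aleph_1}$ pairwise non-embeddable such lines. This paper concerns the opposite extreme, where there are as few minimal orders as possible and every uncountable order contains one.

Shelah conjectured in 1976 that, consistently, every Aronszajn line contains a Countryman line. Moore [11] derived this from the Proper Forcing Axiom (PFA). He concluded that under PFA the uncountable linear orders have a five element basis. PFA also implies that there is a universal Aronszajn line (Moore [12]) and that the Aronszajn lines are well-quasi-ordered (Martinez-Ranero [10]). Martin's Axiom does not even give a two element basis for the Countryman lines [13, 14].

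It has been open since [11] whether large cardinals are needed. König, Larson, Moore and Veličković [7] reduced the hypothesis to less than a Mahlo cardinal, and Krueger and Moore [8] reduced it to an inaccessible. Both arguments pass through a saturation principle $\varphi$ for Aronszajn trees, which is itself equiconsistent with an inaccessible [8].

### New results

Consider the following statements.

* **(D)** For all Aronszajn lines $A$ and $B$, either $A\preceq B$ or $A$ is near $B^*$.
* **(U)** If $B$ is an Aronszajn line each of whose intervals is near its own reverse, then every Aronszajn line embeds into $B$.
* **(BA)** Any two $\aleph_1$-dense sets of reals are isomorphic.

**Theorem A.** *Assume CH and $2^{\aleph_1}=\aleph_2$. There is a proper $\aleph_2$-c.c. poset of size $\aleph_2$ that forces* (D), (U), (BA), $\mathrm{MA}_{\aleph_1}$ *and* $2^{\aleph_0}=\aleph_2$.

**Theorem B.** *The following hold in the extension of Theorem A. Their conjunction is therefore equiconsistent with ZFC.*

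1. *If $Y\subseteq\mathbb R$ has size $\aleph_1$ and $C$ is a Countryman line, then every uncountable linear order contains a copy of $Y$, $\omega_1$, $\omega_1^*$, $C$ or $C^*$.*
2. *There is an Aronszajn line into which every Aronszajn line embeds.*
3. *The Aronszajn lines are better-quasi-ordered by embeddability.*

### The method

We force with finite monotone maps from $A$ to $B$. To amalgamate a condition with a reflection of itself inside a countable model $N$, we must control on which side of each point its reflection lands. So we attach to $N$ an *orientation*, which prescribes this side for all points at once. The possible orientations form a first countable perfect preimage of $\omega_1$. A maximal filter of closed sets in this space makes the choices for different models cohere. This replaces the reflection and saturation principles in earlier proofs.

Maximal closed filters and their traces on models come from the theory of countably compact spaces (Fremlin [6], Balogh [2], Eisworth–Nyikos [5]). Finite level-respecting maps go back to Abraham and Shelah [1]. Our side conditions are a variant of Todorcevic's matrices of models [18]. Section 5 follows the ideas of Laver [9], Moore [12] and Martinez-Ranero [10]. It is included to show that (D) and (U) suffice in place of PFA.

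We use two elementary facts about an order of size $\aleph_1$ containing neither $\omega_1$ nor $\omega_1^*$.

* Every subset has a countable cofinal and coinitial subset.
* Every uncountable subset has an $\aleph_1$-dense suborder, and hence a point with uncountably many of its points on each side.

For the second, identify points with only countably many points between them. The classes are countable by the first fact. Choose one point from each class and discard endpoints.

## 2. Orientations

In Sections 2 and 3 we assume CH. Fix Aronszajn lines $A$ and $B$, with $B$ $\aleph_1$-dense. Let $L=A+B$ be their ordered sum, and take its underlying set to be $\omega_1$. Between Latin letters, $<$ is the order of $L$. Greek letters denote ordinals with their usual order. For distinct $x,y\in L$, put $\operatorname{sg}(x,y)=-1$ if $x<y$, and $\operatorname{sg}(x,y)=1$ otherwise.

For $\delta<\omega_1$, write $x\sim_\delta y$ if $x=y$ or the closed interval between $x$ and $y$ contains no element of $\delta$. We apply $\sim_\delta$ to tuples coordinatewise. It is an equivalence relation with convex classes, and the elements of $\delta$ form singleton classes. It becomes finer as $\delta$ grows, and at a limit $\delta$ it is the intersection of the earlier relations.

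There are only countably many $\sim_\delta$-classes. Indeed, if $\delta$ is enumerated as $\{z_n\}$, then $y\mapsto\sum\{2^{-n}:z_n<y\}$ embeds any set of pairwise inequivalent points of $L\setminus\delta$ into $\mathbb R$.

### The space of markers

Let $\Omega_\delta\subseteq\{-1,1\}^L$ be the set of functions constant on each $\sim_\delta$-class. These sets are compact and metrizable, and they increase with $\delta$. Put
$$X=\{(\delta,o):\delta<\omega_1,\ o\in\Omega_\delta\}\subseteq\omega_1\times\{-1,1\}^L,$$
where $\omega_1$ has its ordinal topology. We call $(\delta,o)\in X$ a *marker* of *level* $\delta$.

If the sections $F_\delta$ of a set $F\subseteq\omega_1\times\{-1,1\}^L$ are closed and increase with $\delta$, then $F$ is closed. For if $o\notin F_\delta$, the product of $[0,\delta]$ with the complement of $F_\delta$ is a neighbourhood of $(\delta,o)$ missing $F$.

In particular $X$ is closed. So the markers of level at most $\delta$ form a compact metrizable open subspace of $X$, and $X$ is first countable. By CH, $|X|=\aleph_1$.

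A *tower* is a decreasing sequence $Z=\langle Z_\xi:\xi<\omega_1\rangle$ of subsets of $L^n$, for some $n<\omega$. Put
$$Z(\delta)=\{y\in(L\setminus\delta)^n: y\in Z_\xi\text{ for all }\xi<\delta\}.$$
Let $F_Z$ be the set of markers $(\delta,o)$ such that for every $y\in Z(\delta)$ there are $\xi<\delta$ and $x\in Z_\xi$ with
$$x_i\not\sim_\xi y_i\quad\text{and}\quad \operatorname{sg}(x_i,y_i)=o(y_i)\qquad\text{for all }i<n.\tag{1}$$
Each $y$ imposes a clopen condition on $o$. As $\delta$ grows, $Z(\delta)$ shrinks and witnesses to (1) persist. So $F_Z$ has closed increasing sections, and is closed.

**Lemma 2.1.** *The sets $F_Z$, together with the tails $\{(\delta,o)\in X:\delta\ge\alpha\}$ for $\alpha<\omega_1$, have the finite intersection property.*

*Proof.* Given $\alpha$ and finitely many towers, take a countable $M\prec H(\omega_2)$ containing them and $L$. Let $\delta=M\cap\omega_1$. We find a common marker of level $\delta$.

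By compactness of $\Omega_\delta$, it suffices to satisfy the conditions imposed by finitely many tuples. Concatenating these tuples and taking the product of the corresponding towers, we reduce to one tower $Z\in M$ and one $y\in Z(\delta)$, say of length $n$.

Let $E=\{(i,j):y_i\sim_\delta y_j\}$. For every $\xi<\delta$ there is $x\in Z_\xi\cap(L\setminus\xi)^n$ with $x_i\sim_\xi x_j$ for all $(i,j)\in E$, namely $y$. By elementarity, $M$ contains a sequence $\langle x^\xi:\xi<\omega_1\rangle$ of such tuples.

We choose uncountable sets $\omega_1=S_0\supseteq\dots\supseteq S_n$ in $M$ and points $z_i\in\delta$ such that $z_i$ lies strictly between $x_i^\xi$ and $y_i$ for all $\xi\in S_{i+1}$. Given $S_i$, the set $\{x_i^\xi:\xi\in S_i\}\in M$ is uncountable. So some $z_i\in M$ has uncountably many of its points on each side. Let $S_{i+1}$ consist of those $\xi\in S_i$ for which $x_i^\xi$ is on the side not containing $y_i$.

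Pick $\xi\in S_n\cap\delta$ with all $z_i\in\xi$, and let $x=x^\xi$. Then $x_i\not\sim_\xi y_i$ for all $i$. If $(i,j)\in E$, then $x_i,x_j$ lie on one side of $z_i$ and $y_i,y_j$ on the other. Hence $\operatorname{sg}(x_i,y_i)=\operatorname{sg}(x_j,y_j)$. So some $o\in\Omega_\delta$ satisfies (1). ∎

Extend this family to a maximal family $\mathcal H$ of closed subsets of $X$ with the finite intersection property. Call $S\subseteq X$ *large* if it meets every member of $\mathcal H$. By maximality, $\mathcal H$ is closed under finite intersections and contains the closure of every large set.

### The marker of a model

Fix a bijection $e:\omega_1\to X$, and let
$$\mathfrak A=(H(\omega_2),\in,\mathcal H,L,A,B,e),$$
with $\mathcal H$ as a predicate. A *model* is a countable elementary substructure $N$ of $\mathfrak A$. Its *level* is $\delta_N=N\cap\omega_1$. Note that $X\cap N=e[\delta_N]$. If $\xi<\delta_N$, then every $\sim_\xi$-class belongs to $N$, since there are only countably many.

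The sets $\overline{F\cap N}$, for $F\in\mathcal H\cap N$, have the finite intersection property. They lie in the compact set of markers of level at most $\delta_N$. Let $m_N$ be the first point of their intersection in the enumeration $e$. Because the tails belong to $\mathcal H$, it has the form
$$m_N=(\delta_N,o_N).$$
It belongs to every $F\in\mathcal H\cap N$. In particular, $m_N\in F_Z$ for every tower $Z\in N$.

**Lemma 2.2.** *Let $N$ be a model and let $S\in N$ be a subset of $X$.*

1. *If $m_N\in S$, then $S$ is large.*
2. *If $S$ is large, then $m_N\in\overline{S\cap N}$.*

*Proof.* If $S$ is not large, it is disjoint from some $F\in\mathcal H\cap N$, so $m_N\notin S$.

If $S$ is large, then $\overline S\in\mathcal H\cap N$, so $m_N$ is in the closure of $\overline S\cap N$. By first countability and elementarity, each point of $\overline S\cap N$ is the limit of a sequence from $S\cap N$. ∎

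We extend largeness to powers of $X$. A subset of $X^0$ is large if it is nonempty. A set $R\subseteq X^{k+1}$ is large if the set of $m\in X$ whose section $\{\vec m:(m,\vec m)\in R\}$ is large is itself large. Supersets of large sets are large.

**Lemma 2.3.** *Let $R\subseteq X^k$.*

1. *Suppose that $N_1,\dots,N_k$ are models having $R$ as an element, that $m_{N_j}\in N_i$ for $j<i$, and that $(m_{N_1},\dots,m_{N_k})\in R$. Then $R$ is large.*
2. *If $N$ is a model, $R\in N$ is large, and $O$ is a neighbourhood of $m_N$, then $R$ meets $(O\cap N)^k$.*

*Proof.* For (1), we show by downward induction on $i$ that the section of $R$ at $(m_{N_1},\dots,m_{N_i})$ is large. This is clear for $i=k$. If it holds for $i>0$, consider the set of $m$ for which the section at $(m_{N_1},\dots,m_{N_{i-1}},m)$ is large. This set belongs to $N_i$ and contains $m_{N_i}$, so it is large by Lemma 2.2(1).

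For (2), use Lemma 2.2(2) to choose the coordinates one at a time in $O\cap N$, keeping the section large. ∎

For models $N$ and $Q$, write $N\lhd Q$ if $N$ is an element of some model isomorphic to $Q$. This depends on $Q$ only through its isomorphism type.

**Lemma 2.4.** *Let $N,K,K',Q$ be models.*

1. *If $\pi:K\to K'$ is an isomorphism, then $m_K=m_{K'}$. If also $N\in K$, then $\pi(N)$ is a model isomorphic to $N$.*
2. *If $N\lhd Q$, then $m_N\in Q$. If $N\in K\lhd Q$, then $N\lhd Q$.*
3. *Let $K=M\cap H(\omega_2)$, where $\mathfrak A\in M\prec H(\chi)$ and $\chi$ is large and regular. Let $\pi:K\to K'$ be an isomorphism. If $N\in K$ and $N\lhd Q\lhd K$, then $\pi(N)\lhd Q$.*

*Proof.* (1) The map $\pi$ fixes the countable ordinals of $K$, and hence its markers. So $\pi(F)\cap K'=F\cap K$ for $F\in\mathcal H\cap K$, which gives $m_K=m_{K'}$. If $N\in K$, then $N\prec K$ and $\pi(N)=\pi[N]\prec K'\prec\mathfrak A$.

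(2) The marker $m_N$ is definable in $\mathfrak A$ from $N$, and isomorphic models contain the same markers. For the second assertion, a model having $K$ as an element includes $K$.

(3) By (1), $Q$ is isomorphic to a model belonging to $K$. By elementarity of $M$, there is then a model $Q'\in K$ with $N\in Q'\cong Q$. So $\pi(N)\in\pi(Q')\cong Q$. ∎

## 3. The forcing

Let $\operatorname{Int}_\delta$ be the set of $b\in B$ for which there are $u<b<v$ in $B$ with $u\sim_\delta v$. This set is disjoint from $\delta$ and decreases with $\delta$. It omits at most two points of $B$ from each class, so it is co-countable in $B$.

For $\sigma\in\{1,-1\}$, let $P_\sigma$ consist of the pairs $p=(f_p,\mathcal N_p)=(f,\mathcal N)$ satisfying the following.

* $f$ is a finite partial map from $A$ to $B$, strictly increasing if $\sigma=1$ and strictly decreasing if $\sigma=-1$.
* $\mathcal N$ is a finite set of models. For $N,Q\in\mathcal N$, if $\delta_N=\delta_Q$ then $N\cong Q$, and if $\delta_N<\delta_Q$ then $N\lhd Q$.
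* For $N\in\mathcal N$, $\delta=\delta_N$, and $a,a'\in\operatorname{dom}f$:
  * **(P1)** if $a\in\delta$, then $f(a)\in\delta$;
  * **(P2)** if $a\notin\delta$, then $f(a)\in\operatorname{Int}_\delta$ and $o_N(f(a))=\sigma\, o_N(a)$;
  * **(P3)** $a\sim_\delta a'$ if and only if $f(a)\sim_\delta f(a')$.

The order is reverse inclusion in both coordinates. The *levels* of a condition are those of its models. By Lemma 2.4(1), each level has a single marker, and (P1)–(P3) depend only on that marker.

If $K$ is a model and $p\in K$, then $(f_p,\mathcal N_p\cup\{K\})$ is a condition. The next lemma therefore shows that $P_\sigma$ is proper.

**Lemma 3.1.** *Let $\chi$ be large and regular, let $M\prec H(\chi)$ be countable with $\mathfrak A\in M$, and let $K=M\cap H(\omega_2)$. Every condition having $K$ among its models is $(M,P_\sigma)$-generic.*

*Proof.* Let $D\in M$ be dense, and let $r=(f,\mathcal N)\in D$ with $K\in\mathcal N$. It suffices to find $r'\in D\cap M$ compatible with $r$.

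**Step 1: copies of $r$.** Let $\delta=\delta_K$. List the levels of $r$ that are at least $\delta$ as $\delta=\delta_1<\dots<\delta_k$, and let $\vec m$ list their markers. Write
$$f=f_0\cup\{(a_i,b_i):i<n\},$$
where $f_0\subseteq\delta\times\delta$ and $a_i,b_i\notin\delta$. Put $y=(a_0,\dots,a_{n-1},b_0,\dots,b_{n-1})$.

Call $N\in\mathcal N$ *low* if $\delta_N<\delta$. For each low $N$ we have $N\lhd K$. So we may fix a model $\widehat N\in K$ and an isomorphism $\pi_N$ from $K$ onto a model, with $\pi_N(\widehat N)=N$.

Choose $\alpha<\delta$ above all low levels, such that $f_0\subseteq\alpha\times\alpha$ and such that $\sim_\alpha$ and $\sim_\delta$ agree on the coordinates of $y$.

A *copy* is a triple $(r',\vec m',y')$, with $r'=(f',\mathcal N')\in D$ and $y'=(a'_0,\dots,a'_{n-1},b'_0,\dots,b'_{n-1})$, such that:

* $f'=f_0\cup\{(a'_i,b'_i):i<n\}$ and $y'\sim_\alpha y$;
* the isomorphism types of the members of $\mathcal N'$ of level below $\alpha$ are exactly those of the models $\widehat N$;
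* $r'$ has exactly $k$ levels $\ge\alpha$, and $\vec m'$ lists their markers in increasing order of level;
* $\widehat N\lhd Q$ for each low $N$ and each $Q\in\mathcal N'$ of level $\ge\alpha$.

The triple $(r,\vec m,y)$ is a copy. The definition mentions $y$ only through the $\sim_\alpha$-classes of its coordinates, so the set of copies belongs to $M$. Its projection
$$R=\{(\vec m',y'):(r',\vec m',y')\text{ is a copy for some }r'\}\subseteq X^k\times L^{2n}$$
therefore belongs to $K$.

**Step 2: choosing a copy.** For $x\in L^{2n}$ and $\xi<\omega_1$, let
$$R(x,\xi)=\{\vec m':(\vec m',y')\in R\text{ for some }y'\sim_\xi x\},$$
and let $Z_\xi=\{x:R(x,\xi)\text{ is large}\}$. Then $Z$ is a tower in $K$. If $\xi<\delta$, then $R(x,\xi)\in K$ for every $x$, because it depends only on the $\sim_\xi$-classes of the coordinates of $x$.

We claim that $y\in Z(\delta)$. Let $N_1=K$. For $1<i\le k$, choose a model $N_i$ with $K\in N_i$ that is isomorphic to the members of $\mathcal N$ of level $\delta_i$. By Lemma 2.4, $\vec m=(m_{N_1},\dots,m_{N_k})$, and $m_{N_j}\in N_i$ for $j<i$. For $\xi<\delta$, the set $R(y,\xi)$ belongs to every $N_i$ and contains $\vec m$. It is large by Lemma 2.3(1), which proves the claim.

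Since $m_K\in F_Z$, there are $\xi<\delta$ and $x\in Z_\xi$ satisfying (1) for $y$ and $o_K$. Consider the neighbourhood
$$O=\{(\gamma,o)\in X:\gamma>\xi\text{ and }o(y_j)=o_K(y_j)\text{ for all }j<2n\}$$
of $m_K$. By Lemma 2.3(2), there is $\vec m'\in R(x,\xi)\cap(O\cap K)^k$. By elementarity, there is a copy $(r',\vec m',y')\in M$ with $y'\sim_\xi x$. Since classes are convex,
$$y'_j\not\sim_\xi y_j\quad\text{and}\quad\operatorname{sg}(y'_j,y_j)=o_K(y_j)\qquad\text{for all }j<2n.\tag{2}$$

Call the levels of $r'$ that are $\ge\alpha$ *new*. They lie strictly between $\xi$ and $\delta$. We show that $(f\cup f',\mathcal N\cup\mathcal N')$ is a condition.

**Step 3: the models.** Let $N\in\mathcal N$ and $Q\in\mathcal N'$. Note that $Q\in K$.

* If $\delta_N\ge\delta$, then $K\cong N$ or $K\lhd N$, so $Q\lhd N$.
* If $N$ is low and $\delta_Q<\alpha$, then $Q$ is isomorphic to a member of $\mathcal N$, and $N$ to a member of $\mathcal N'$. The required relation is inherited from $r$ if $\delta_N\le\delta_Q$, and from $r'$ otherwise.
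* If $N$ is low and $\delta_Q\ge\alpha$, then $\widehat N\lhd Q$. So $N=\pi_N(\widehat N)\lhd Q$ by Lemma 2.4(3).

**Step 4: the map.** We claim that for all $i,j<n$ and every new level $\gamma$,
$$a'_i\not\sim_\gamma a_j,\qquad b'_i\not\sim_\gamma b_j,\qquad \operatorname{sg}(b'_i,b_j)=\sigma\operatorname{sg}(a'_i,a_j).\tag{3}$$

Suppose first that $a_i\not\sim_\delta a_j$. Then $b_i\not\sim_\delta b_j$ by (P3), and both pairs are already inequivalent at $\alpha$. Since $y'\sim_\alpha y$ and $\gamma\ge\alpha$, (3) follows from the monotonicity of $f$.

Suppose instead that $a_i\sim_\delta a_j$. Then $b_i\sim_\delta b_j$, and both pairs are equivalent at $\xi$. By (2), $a'_i\not\sim_\xi a_j$ and $b'_i\not\sim_\xi b_j$. By (2) and (P2),
$$\operatorname{sg}(b'_i,b_j)=o_K(b_i)=\sigma\, o_K(a_i)=\sigma\operatorname{sg}(a'_i,a_j).$$
Since $\gamma>\xi$, this proves (3). In particular, $f\cup f'$ is a strictly monotone function in the required direction.

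**Step 5: (P1)–(P3).** At a level $\ge\delta$, all points of $f'$ belong to the level and form singleton classes. The requirements therefore follow from those for $r$.

A level below $\alpha$ has the same marker in $r$ and $r'$. Only (P3) for pairs $a'_i,a_j$ needs checking. It follows from (P3) for $a_i,a_j$, because $y'\sim_\alpha y$.

Finally, let $(\gamma,o)$ be the marker of a new level. The requirements hold for $f'$. For $j<n$ we have $a_j\notin\gamma$ and $b_j\in\operatorname{Int}_\delta\subseteq\operatorname{Int}_\gamma$. Since $(\gamma,o)\in O$, we also have $o(b_j)=\sigma\, o(a_j)$. This gives (P1) and (P2). Requirement (P3) holds for $a_i,a_j$ because $\alpha\le\gamma<\delta$, and for $a'_i,a_j$ by (3). The points of $f_0$ form singleton classes. ∎

### The isomorphism condition

Shelah's $\aleph_2$-p.i.c. [17, VIII, Definition 2.1] for a poset $P$ concerns certain isomorphisms $h:M_0\to M_1$ between countable elementary submodels of a large $H(\chi)$, all of which satisfy $P\in M_0\cap M_1$ and $h(P)=P$. It requires that for each $p\in P\cap M_0$ there be an $(M_0,P)$-generic $q\le p,h(p)$ such that
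$$q\Vdash\ r\in\dot G\iff h(r)\in\dot G\qquad\text{for all }r\in P\cap M_0.\tag{4}$$
We verify this for every isomorphism fixing $P$.

**Lemma 3.2.** *The poset $P_\sigma$, and its restriction below any condition, has the $\aleph_2$-p.i.c.*

*Proof.* By tagging conditions with $\mathfrak A$, we may assume that $\mathfrak A$ is definable from the poset. So $h(\mathfrak A)=\mathfrak A$. Let $K_i=M_i\cap H(\omega_2)$. Then $\pi=h\restriction K_0$ is an isomorphism of models. For a condition $r\in M_0$ we have $h(r)=(f_r,\pi[\mathcal N_r])$.

Suppose that $s$ is a condition with $K_0,K_1\in\mathcal N_s$, and that $N\in\mathcal N_s\cap K_0$. We claim that adding $\pi(N)$ to $\mathcal N_s$ gives a condition. Since $\pi(N)\cong N$, no new marker appears. Let $Q\in\mathcal N_s$.

* If $\delta_Q\le\delta_N$, the required relation between $Q$ and $\pi(N)$ follows from that between $Q$ and $N$.
* If $\delta_N<\delta_Q<\delta_{K_0}$, then $\pi(N)\lhd Q$ by Lemma 2.4(3).
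* If $\delta_Q\ge\delta_{K_0}$, then $\pi(N)\lhd Q$, because $\pi(N)\in K_1$ and either $K_1\cong Q$ or $K_1\lhd Q$.

This proves the claim. Applying it repeatedly, we see that if such an $s$ extends $r\in M_0$, then $s$ is compatible with $h(r)$. The same holds for $h^{-1}$.

Given $p\in M_0$, the pair $(f_p,\mathcal N_p\cup\{K_0,K_1\})$ is a condition. Let $q$ extend both it and $h(p)$. Then $q$ is generic by Lemma 3.1, and the preceding paragraph gives (4). All conditions constructed extend $p$, so the argument also applies below a fixed condition. ∎

### Making the map total

**Lemma 3.3.** *Suppose that the following holds.*

> **(R)** *For every model $N$, every $a\in A\setminus\delta_N$, and all $u<v$ in $B\cap\delta_N$, there is $b\in(u,v)\cap\operatorname{Int}_{\delta_N}$ with $o_N(b)=o_N(a)$.*

*Then $P_1$ forces $A\preceq B$.*

*Proof.* Given a condition $(f,\mathcal N)$ and $a\in A\setminus\operatorname{dom}f$, we add $a$ to the domain. After adding a model, we may assume that the levels are $\delta_1<\dots<\delta_k$ with $a\in\delta_k$. Choose $N_i\in\mathcal N$ of level $\delta_i$.

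Let $j<k$ be the number of $i$ with $a\notin\delta_i$. Let $l\le j$ be the number of $i$ for which $a$ is $\sim_{\delta_i}$-equivalent to a point of $\operatorname{dom}f$. Both sets of indices are initial segments.

Let $a^-$ and $a^+$ be the nearest points of $\operatorname{dom}f$ below and above $a$, when they exist. If $l>0$, convexity gives $c\in\{a^-,a^+\}$ with $c\sim_{\delta_l}a$. In that case, let $E$ be the intersection of $B$ with the $\sim_{\delta_l}$-class of $f(c)$. If $l=0$, let $E=B$. Put
$$J=E\cap[f(a^-),f(a^+)],$$
omitting any bound that does not exist.

The convex set $J$ has at least two points. This is clear if $l=0$. Otherwise $f(c)$ is one of the bounds, and by (P2) it is not an endpoint of $E$.

Next, $J$ meets $\delta_{l+1}$. Since $E\in N_{l+1}$, the set $E\cap\delta_{l+1}$ is cofinal and coinitial in $E$. So if $J$ missed $\delta_{l+1}$, it would be neither an initial nor a final segment of $E$. Both bounds would then exist and lie in $E$, giving $f(a^-)\sim_{\delta_{l+1}}f(a^+)$. By (P3) and convexity, $a^-\sim_{\delta_{l+1}}a$, contrary to the definition of $l$.

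Take $z\in J\cap\delta_{l+1}$. Each of the two open half-lines of $B$ determined by $z$ has a cofinal and coinitial subset contained in $\delta_{l+1}$. So $J$ contains a second point of $\delta_{l+1}$. Let $I_{l+1}$ be the interval between these two points. It is disjoint from $\operatorname{ran}f$.

Now suppose that $l<i\le j$ and that $I_i$ is an interval of $B$ with endpoints in $\delta_i$. By (R), choose $b_i\in I_i\cap\operatorname{Int}_{\delta_i}$ with $o_{N_i}(b_i)=o_{N_i}(a)$. The $\sim_{\delta_i}$-class of $b_i$ is contained in $I_i$, has more than one point, and belongs to $N_{i+1}$. Choose two of its points in $\delta_{i+1}$ as the endpoints of $I_{i+1}$.

Finally, choose $b\in I_{j+1}\cap\delta_{j+1}$. The map $f\cup\{(a,b)\}$ is strictly increasing. It satisfies (P1)–(P3) at each level $\delta_i$:

* If $i\le l$, then $a\sim_{\delta_i}c$, $b\sim_{\delta_i}f(c)$, and $b\in\operatorname{Int}_{\delta_i}$.
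* If $l<i\le j$, then $b\sim_{\delta_i}b_i$ and $b\in\operatorname{Int}_{\delta_i}$. Moreover, $a$ is equivalent to no point of $\operatorname{dom}f$, and $b$ to no point of $\operatorname{ran}f$.
* If $i>j$, then $a,b\in\delta_i$. ∎

**Theorem 3.4 (CH).** *Let $A$ and $B$ be any Aronszajn lines.*

1. *Some proper $\aleph_2$-p.i.c. poset of size at most $2^{\aleph_1}$ forces that $A\preceq B$ or $A$ is near $B^*$.*
2. *If every interval of $B$ is near its reverse, then some such poset forces $A\preceq B$.*

*Proof.* The conditions of $P_\sigma$ lie in $H(\omega_2)$, so $|P_\sigma|\le2^{\aleph_1}$.

(1) Passing to a suborder, assume that $B$ is $\aleph_1$-dense. Let
$$F=\{(\delta,o)\in X:o(a)=o(b)\text{ for all }a\in A\setminus\delta\text{ and }b\in\operatorname{Int}_\delta\}.$$
This set has closed increasing sections, so it is closed. It is definable in $\mathfrak A$, so it belongs to every model.

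If $F\in\mathcal H$, then $m_N\in F$ for every model $N$. Since $\operatorname{Int}_{\delta_N}$ meets every interval of $B$, (R) holds. So $P_1$ forces $A\preceq B$.

If $F\notin\mathcal H$, then $F$ is not large. Take $M$ and $K$ as in Lemma 3.1. By Lemma 2.2(1), $m_K\notin F$. So there are $a\in A\setminus\delta_K$ and $b\in\operatorname{Int}_{\delta_K}$ with $o_K(b)=-o_K(a)$. Then
$$p_0=(\{(a,b)\},\{K\})$$
is an $(M,P_{-1})$-generic condition. It forces that the generic decreasing map belongs to $M[\dot G]$ and has the point $a\notin M[\dot G]$ in its domain. So that map is uncountable. Use $P_{-1}$ below $p_0$.

(2) After removing its endpoints, $B$ is $\aleph_1$-dense. We verify (R). Given $N$ and $u<v$ in $B\cap\delta_N$, there is an uncountable strictly decreasing partial map $g\in N$ from $(u,v)$ to itself. Choose $b\in\operatorname{dom}g$ with $b,g(b)\in\operatorname{Int}_{\delta_N}$.

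Let $Z$ be the tower whose constant value is the graph of $g$. Since $m_N\in F_Z$, there is $x\in\operatorname{dom}g$ with
$$o_N(b)=\operatorname{sg}(x,b)=-\operatorname{sg}(g(x),g(b))=-o_N(g(b)).$$
So both signs occur on $(u,v)\cap\operatorname{Int}_{\delta_N}$, and Lemma 3.3 applies. ∎

## 4. Proof of Theorem A

Besides preservation of properness under countable support iteration, we use two standard results.

* **Shelah [17, VIII, §2].** A proper poset of size $\aleph_1$ has the $\aleph_2$-p.i.c. Under CH, a countable support iteration of proper $\aleph_2$-p.i.c. posets is $\aleph_2$-c.c. if its length is at most $\omega_2$, and preserves CH if its length is less than $\omega_2$.
* **Baumgartner [3].** Under CH, any two $\aleph_1$-dense sets of reals can be made isomorphic by a c.c.c. poset of size $\aleph_1$.

Form a countable support iteration of length $\omega_2$. At each stage, a bookkeeping function presents an object coded by a subset of $\omega_1$, to be treated as one of four tasks:

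1. a pair of Aronszajn lines, for which we use Theorem 3.4(1);
2. a pair satisfying the hypothesis of Theorem 3.4(2), for which we use that result;
3. a pair of $\aleph_1$-dense sets of reals, for which we use Baumgartner's poset;
4. a c.c.c. poset of size at most $\aleph_1$, with which we force.

If the object is not of the stated kind, we force trivially.

Inductively, every proper initial segment of the iteration is proper and $\aleph_2$-c.c., and preserves CH. By counting names, it has a dense set of size at most $\aleph_2$ and preserves $2^{\aleph_1}=\aleph_2$. So the next iterand exists and has size at most $\aleph_2$.

The whole iteration is likewise proper and $\aleph_2$-c.c., with a dense set of size $\aleph_2$. Every subset of $\omega_1$ in the extension appears at an intermediate stage. We can therefore arrange that every task is presented cofinally often.

Consider an instance of (D), (U), (BA) or $\mathrm{MA}_{\aleph_1}$ in the final model. For $\mathrm{MA}_{\aleph_1}$ it suffices to consider posets of size at most $\aleph_1$. The instance appears at an intermediate stage, together with its $\aleph_1$ many nearness witnesses in the case of (U), or its dense sets in the case of $\mathrm{MA}_{\aleph_1}$.

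Being Aronszajn, $\aleph_1$-dense or c.c.c. is downward absolute between models with the same $\omega_1$. So the instance is treated at a later stage, and the conclusion obtained there persists. Finally, $2^{\aleph_0}=\aleph_2$ follows from $\mathrm{MA}_{\aleph_1}$ and counting names. ∎

## 5. Proof of Theorem B

We work in ZFC with (D), (U) and (BA). Let $C$ be a Countryman line. Since $C$ is not near $C^*$, (D) gives:

* **(a)** $C$ embeds into each of its uncountable suborders.

The same holds for $C^*$. Applying (D) with target $C$ now gives:

* **(b)** An Aronszajn line that does not contain $C^*$ embeds into $C$.

Again the same holds with $C$ and $C^*$ exchanged.

### The basis

Let $A$ be an Aronszajn line. By (D), either $C\preceq A$ or $C$ is near $A^*$. In the second case $C\preceq A^*$ by (a), so $C^*\preceq A$.

Let $Y\subseteq\mathbb R$ have size $\aleph_1$. It is contained in the $\aleph_1$-dense set $\{y+q:y\in Y,\ q\in\mathbb Q\}$. Every uncountable set of reals has an $\aleph_1$-dense subset, so by (BA) it contains a copy of $Y$.

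Every uncountable linear order contains $\omega_1$, $\omega_1^*$, an uncountable set of reals, or an Aronszajn line. This proves B(1).

### A universal line

We use the line of [12]. Let $W=C^*+\{0\}+C$. Let $\eta_C$ be the set of eventually zero sequences in $W^\omega$, ordered lexicographically.

By induction on $n$, every uncountable subset of $W^n$ is near $W$. So the same is true of $\eta_C$, which is therefore Aronszajn.

Given $x<y$ in $\eta_C$, choose $n$ beyond both supports and fix $c>0$ in $W$. The sequences $(x\restriction n)^\frown(c,w,0,0,\dots)$, for $w\in W$, form a copy of $W$ in $(x,y)$. So every interval is near its reverse, and $\eta_C$ is universal by (U). This proves B(2).

### Better-quasi-ordering

We use the standard facts that finite unions of better-quasi-orders (bqos), and finite sequences over a bqo, are bqo. We also use Laver's tree theorem [9, §2] in the following form: rooted trees of height at most $\omega$, labelled from a finite set, are bqo under injections preserving meets and labels.

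Replace $C$ by an $\aleph_1$-dense suborder. We need two observations.

* **(c)** Let $I\in\{\mathbb Q,C,C^*\}$. A sum of finite orders indexed by a suborder of $I$ embeds into $I$.

This is clear if the sum is countable. Otherwise each of its uncountable subsets is near $I$. It is then an Aronszajn line not containing $I^*$, and (b) applies.

* **(d)** We have $\sum_{i\in I}L_i\preceq\sum_{j\in J}K_j$ in either of these cases:
  * $I=J\in\{\omega,\omega^*\}$, and each $L_i$ embeds into $K_j$ for infinitely many $j$;
  * $J$ is a dense order equivalent to $\mathbb Q$, $C$ or $C^*$, $I\preceq J$, and each $L_i$ embeds into $K_j$ for a dense set of $j$.

The first case is immediate. In the second, (c) embeds $I$ with every point doubled into $J$. This gives disjoint intervals of $J$ ordered like $I$, and we choose a suitable index in each.

Call a sum $\sum_{i\in I}L_i$, with $I\in\{\omega,\omega^*,\mathbb Q,C,C^*\}$, *regular* if for every $i$ the set $\{j:L_i\preceq L_j\}$ is infinite (for $\omega,\omega^*$) or dense (for $\mathbb Q,C,C^*$). The *blocks* are the members of the least class that contains the one-point order and is closed under regular sums. Let $\mathcal S$ be the class of orders equivalent to a finite, possibly empty, sum of blocks.

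**Lemma 5.1.** *The class $\mathcal S$ is bqo and is closed under sums indexed by subsets of $\mathbb Z$.*

*Proof.* Each block $H$ has a well-founded construction tree. A node $t$ represents a block $H_t$. It is labelled by the index order of the sum forming $H_t$, or by a special label if it is a leaf.

Suppose that $\phi$ embeds the labelled tree of $H$ into that of $K$. We show by induction on rank that $H_t\preceq K_{\phi(t)}$. This is trivial for leaves. If $s$ is a child of $t$, then $\phi(s)$ lies at or above a child $s'$ of $\phi(t)$. So $H_s\preceq K_{\phi(s)}\preceq K_{s'}$. Regularity and (d) now give $H_t\preceq K_{\phi(t)}$.

Hence $H\preceq K$. By Laver's theorem the blocks are bqo, and so is $\mathcal S$.

In an $\omega$-sequence from a well-quasi-order, all but finitely many terms lie below infinitely many others. So an $\omega$-sum of blocks is a finite sum of blocks followed by a regular sum. The case of $\omega^*$ is symmetric, and the closure assertion follows. ∎

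All universal Aronszajn lines are equivalent. The next lemma therefore completes the proof of B(3).

**Lemma 5.2.** *Every Aronszajn line $A$ is universal or belongs to $\mathcal S$.*

*Proof.* Suppose that neither holds. Put $x\approx y$ if every convex subset of the closed interval between $x$ and $y$ belongs to $\mathcal S$. This is an equivalence relation with convex classes.

A convex subset of a class has countable cofinality and coinitiality, so it belongs to $\mathcal S$ by Lemma 5.1. It follows that there is more than one class and that no two classes are adjacent. Thus $\Lambda=A/{\approx}$ is a dense order, and it embeds into $A$.

If every interval of $\Lambda$ contained both $C$ and $C^*$, then $\Lambda$ would be universal by (U), and so would $A$. Hence there are an interval $\Lambda_0$ and $I\in\{\mathbb Q,C,C^*\}$ such that every interval contained in $\Lambda_0$ is equivalent to $I$. To see this, take a countable interval if there is one. Otherwise take an interval omitting $C$ or $C^*$, and use (a) and (b).

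For each class, fix an equivalent finite sum of blocks, and call these blocks its *summands*. For an interval $J\subseteq\Lambda_0$, let $\mathcal D(J)$ be the set of order types of blocks that embed into a summand of some class in $J$. The downward closed subsets of a well-quasi-order are well-founded under inclusion. So we may choose $J$ with $\mathcal D(J)$ minimal. Then each summand of a class in $J$ embeds into densely many classes in $J$.

There are at most $|I|$ such summands. By a recursion of length $|I|$, partition $I$ into $|I|$ dense sets. We obtain a regular sum $H=\sum_{i\in I}H_i$ whose terms are exactly these summands, each occurring densely often. By (c) and (d), for every interval $J'\subseteq J$,
$$\bigcup J\ \preceq\ H\ \preceq\ \bigcup J'.$$
So the union of any convex subset of $J$ with at least two elements is equivalent to the block $H$.

Every convex subset of $\bigcup J$ is the sum of at most one such union and at most two convex subsets of classes. It therefore belongs to $\mathcal S$. Thus all points of $\bigcup J$ are $\approx$-equivalent, which is impossible since $J$ contains more than one class. ∎

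The hypotheses of Theorem A hold in the constructible universe, which gives the equiconsistency assertion. This completes the proof of Theorem B.

## 6. Concluding remarks

The forcing of Theorem A preserves all cardinals. Over the constructible universe it therefore yields a model with a Kurepa tree, and hence with a non-saturated Aronszajn tree (see [8, §2]). So the five element basis implies neither Aronszajn tree saturation nor the principle $\varphi$ used in [7, 8].

Our iteration needs CH at intermediate stages and ends with $2^{\aleph_0}=\aleph_2$. It does not decide whether Shelah's conjecture is consistent with CH or with $2^{\aleph_0}>\aleph_2$.
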